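\documentclass{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb C}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bF}{\mathbb F}
\newcommand{\bT}{\mathbb T}
\newcommand{\bfk}{\mathbf k}
\newcommand{\bfH}{\mathbf H}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cW}{\mathcal W}
\newcommand{\OC}{\mathcal{OC}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\def\co{\colon\thinspace}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defin}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title{A geometric obstruction to generating the Fukaya category}
\author{Claude}
\date{Autonomous unpublished manuscript}

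\begin{document}
\begin{abstract}
We show that the hypothesis of Abouzaid's generation criterion has a second consequence: a closed Lagrangian which is Hamiltonian isotopic to one of its images under the Liouville flow must be exact. In every even dimension at least $4$, we then find Liouville manifolds on which no collection of Lagrangians satisfies the criterion, and whose wrapped Fukaya category has no finite set of split-generators. From dimension $6$ on, we obtain Liouville domains with handles of index at most half the dimension which are not Weinstein up to homotopy; from dimension $8$ on, these are balls. The proof compares a Cardy relation with the action of the Liouville flow on the Novikov parameter.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Let $(M,\lambda)$ be a Liouville manifold of dimension $2n$, and write $\psi^\rho$ for its Liouville flow at time $\log\rho$. Abouzaid's criterion \cite[Theorem 1.1]{A} states that a collection $\cB$ of exact Lagrangians split-generates the wrapped Fukaya category $\cW$ whenever the identity lies in the image of the open-closed map
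\begin{equation}\label{eq:OC}
\OC\co HH_*(\cB,\cB)\to SH^*(M).
\end{equation}
Following Ganatra \cite{G}, we call $M$ \emph{non-degenerate} if some $\cB$ has this property, and \emph{degenerate} otherwise. We shall draw a further conclusion from this hypothesis, and use it to show that the hypothesis cannot be removed.

A closed connected Lagrangian $K\subset M$ will be called \emph{self-similar} if it is Hamiltonian isotopic to $\psi^\rho(K)$ for some $\rho\neq1$. Exact Lagrangians have this property. Definition \ref{def:selfsimilar} extends the notion to immersions.

\begin{thm}[Exactness Criterion]\label{thm:main}
If the identity lies in the image of \eqref{eq:OC}, then every self-similar Lagrangian in $M$, embedded or immersed, is exact.
\end{thm}

\begin{rem}
In the embedded case, nothing is assumed about the orientability of $K$, its Maslov class, or the discs that it bounds. Arnaud and Fejoz \cite{AF} proved that a submanifold which is isotropic, and invariant under a conformally exact symplectic diffeomorphism, is exact provided that the diffeomorphism acts trivially on its first cohomology. The content of Theorem \ref{thm:main} lies in the case where this action is not trivial.
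\end{rem}

The widest class of manifolds known to satisfy the criterion comes from the work of Chantraine, Dimitroglou Rizell, Ghiggini and Golovko \cite{CDGG} and of Ganatra, Pardon and Shende \cite{GPS}. We shall use \cite[Theorem 1.4]{CDGG}: \emph{if $M$ is a Weinstein manifold of finite type and $\cB$ consists of the cocore planes, then \eqref{eq:OC} is an isomorphism.} For the non-Weinstein $4$-manifolds associated to Anosov flows, Cieliebak, Lazarev, Massoni and Moreno \cite[Theorems 1 and 2]{CLMM} showed that the subcategory of cylinders over closed orbits fails the criterion, and is not finitely split-generated. They left open whether other Lagrangians remedy this; see also the introduction of \cite{DR}. To our knowledge, no Liouville manifold was known to be degenerate.

\begin{thm}\label{thm:degenerate}
For every $n\geq2$ there is a degenerate Liouville manifold of dimension $2n$, with trivial tangent bundle, containing a sequence of graded spin objects of $\cW$ such that any finite collection of Lagrangians split-generates only finitely many of them. For $n=2$, every torus bundle manifold (Section \ref{sec:torus}) is an example. For $n\geq4$, there is an example which is the completion of a ball.
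\end{thm}

The range of dimensions is optimal, since Liouville surfaces are Weinstein up to homotopy. Liouville domains which are not Weinstein go back to McDuff \cite{McD}, but the examples known to us are all detected by their topology. Breen and Christian \cite[Question 1.2]{BC} ask whether a Liouville domain with the homotopy type of a half-dimensional complex must be homotopic to a Weinstein domain. The answer is negative:

\begin{thm}\label{thm:weinstein}
For every $n\geq3$ there is a simply connected Liouville domain of dimension $2n$, with a handle decomposition of index at most $n$, which has no symplectic embedding into a non-degenerate Liouville manifold of dimension $2n$. In particular, it embeds symplectically in no Weinstein manifold of this dimension, whether of finite type or not. For $n\geq4$, the domain may be taken to be diffeomorphic to a ball.
\end{thm}

Taking the boundary connected sum with such a ball, we find that \emph{every} Liouville domain of dimension at least $8$ carries a degenerate Liouville structure in the same homotopy class of almost complex structures. We do not know whether the $6$-ball carries one, nor do we settle the question of Breen and Christian in dimension $4$.

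To prove Theorem \ref{thm:main}, suppose that $K$ is self-similar and not exact. Floer theory with $K$ defines an $A_\infty$ module over $\cB$ on a finite dimensional vector space over a field $\bF$ of Novikov type. The field has an automorphism $\sigma$, which multiplies exponents by $\rho$, and a derivation $D$. We regard the module structure as an element $m$ of the algebra $\cE$ of module pre-endomorphisms, and write $\partial_m$ for the resulting differential on $\cE$. The class of a point in $K$ acts on the module by an element $e\in\cE$. In Section \ref{sec:module} we prove:

\begin{prop}\label{prop:module}
\begin{enumerate}
\item The modules $\sigma(m)$ and $m$ are quasi-isomorphic.
\item There are elements $e_\nu,e'_\nu\in\cE$ such that $\partial_me_\nu=0$ and
\[ e=\partial_m e'_\nu+Dm\cdot e_\nu. \]
\end{enumerate}
\end{prop}

The first part reflects the fact that the Liouville flow acts trivially on exact Lagrangians while it rescales areas. The second says that the point class is a multiple of the Kodaira--Spencer class $Dm$. Next, each Hochschild cycle $z$ defines a trace $\tau_z\co\cE\to\bF$ which vanishes on the image of $\partial_m$. Section \ref{sec:cardy} computes it using annuli:

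\begin{prop}\label{prop:cardy}
If $\OC(z)$ represents the identity, then $\tau_z(e)=1$.
\end{prop}

The last ingredient is algebraic, and is proved in Appendix \ref{sec:algebra}.

\begin{lem}\label{lem:algebra}
If $\sigma(m)$ and $m$ are quasi-isomorphic, then $\tau_z(Dm\cdot\phi)=0$ for every Hochschild cycle $z$ and every $\phi\in\cE$ with $\partial_m\phi=0$.
\end{lem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Choose a cycle $z$ whose image represents the identity. It involves finitely many objects, so we may assume that $\cB$ is finite. If $K$ were self-similar and not exact, the three statements above would give
\[ 1=\tau_z(e)=\tau_z(\partial_me'_\nu)+\tau_z(Dm\cdot e_\nu)=0.\qedhere \]
\end{proof}

Theorem \ref{thm:weinstein} is proved in Section \ref{sec:examples}, and Theorem \ref{thm:degenerate} in Section \ref{sec:generation}.

Several of our tools are borrowed. The Cardy relation and the moduli space of annuli are those of \cite{A}; versions for non-exact Lagrangians, in other frameworks, appear in \cite{RS,AFOOO}. Kodaira--Spencer classes of modules over Fukaya categories are studied by Seidel in \cite{flux}. Counting curves below the threshold for bubbling is due to Chekanov \cite{Ch}, and Lemma \ref{lem:algebra} rests on a variant of Voigt's lemma on orbits in varieties of modules (see \cite{Gab}).

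\subsubsection*{Conventions}
We use the model of $\cW$ from \cite{A}, allowing countably many objects. Its non-degeneracy assumptions are achieved by a generic choice of contact hypersurface and Hamiltonian. We work over an algebraic closure $\bfk$ of $\bF_2$ and ignore gradings, so that there are no signs. Hitting the identity and split-generation are both preserved when we pass from $\bZ$ to $\bfk$ and forget gradings. The theorems therefore hold for the graded integral category of \cite{A}. We make no claim over fields of other characteristics. Transversality and gluing are used in the same form as in \cite{A,S}; the estimates which differ from those of \cite{A} are proved in Appendix \ref{sec:energy}.

\section{Geometric preliminaries}\label{sec:prelim}
\subsection{Floer data}
Let $\omega=d\lambda$, and let $r$ be the radial coordinate on the end of $M$. We write $\cJ(M)$ for the space of compatible almost complex structures which are of contact type, meaning $\lambda\circ J=dr$, outside a compact set. In families, this set is required to be locally uniform. As in \cite{A}, wrapped Floer complexes are defined by a Hamiltonian $H$, equal to $r^2$ at infinity, and a family $I_t\in\cJ(M)$. Symplectic cohomology is defined by $H+F$, where $F\co S^1\times M\to[0,\infty)$ is bounded and vanishes near a sequence of levels $r=R_i\to\infty$.

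Let $K$ be a closed connected $n$-manifold. We consider punctured Riemann surfaces $S$ with one boundary component labelled by $K$, and the others by objects $L$ of $\cW$; we speak of the $K$-boundary and the $L$-boundary. A \emph{Floer datum} consists of a $1$-form $\bfH$ on $S$ with values in $C^\infty(M)$, a map $J_S\co S\to\cJ(M)$, a positive function $c$ on the $L$-boundary, and a family of Lagrangian immersions $\iota_\xi\co K\to M$ parametrised by the points $\xi$ of the $K$-boundary. On the ends, all of these are translation invariant and $\bfH$ is a multiple of $dt$. A \emph{solution} is a map $u\co S\to M$, together with a map $\gamma$ from the $K$-boundary to $K$, such that
\begin{equation}\label{eq:floer}
(du-X_{\bfH})^{0,1}=0,\qquad u(\xi)\in\psi^{c(\xi)}L,\qquad u(\xi)=\iota_\xi(\gamma(\xi)),
\end{equation}
the last two conditions being imposed on the respective parts of the boundary.

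We call the datum \emph{convex} if, outside a compact subset of $M$,
\begin{equation}\label{eq:convex}
\bfH=r^2\alpha+G\beta,\qquad \alpha\wedge\beta=0,\qquad d\alpha\leq0,\qquad d_S(G\beta)\leq0.
\end{equation}
Here $\alpha$ and $\beta$ are real $1$-forms which vanish on the $L$-boundary, and $G\co S\times M\to\bR$ vanishes near an unbounded sequence of levels of $r$. The data defining $\mu^d$ in \cite[\S4.1]{A} satisfy \eqref{eq:convex} with $G=0$. So do those defining $\OC$ in \cite[\S5.3]{A}, with $G$ a rescaling of $F$ and $\beta$ a cut-off of $dt$ on the cylindrical end. Since $K$ is compact, we need not impose any condition on $\alpha$ along the $K$-boundary.

The \emph{rescaling} of a datum by $a>0$ replaces $\bfH$ by $a\,\bfH\circ\psi^{1/a}$, and pushes forward the almost complex structures and boundary conditions by $\psi^a$. Composition with $\psi^a$ identifies the solutions of the two equations. Data related in this way are called conformally equivalent in \cite{A}.

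\subsection{Self-similar immersions}
Given a Lagrangian immersion $\iota\co K\to M$ and $J\in\cJ(M)$, consider non-constant $J$-holomorphic maps from the closed upper half-plane to $M$, with relatively compact image, whose boundary values lift continuously to $K$. Let $\hbar(\iota,J)\in[0,\infty]$ be the infimum of their areas.

\begin{defin}\label{def:selfsimilar}
The immersion $\iota$ is \emph{self-similar} if there are a number $\rho>1$, a diffeomorphism $h$ of $K$, and a path of Lagrangian immersions $\iota_s$, $s\in[0,1]$, such that:
\begin{enumerate}
\item $\iota_0=\iota$, $\iota_1=\psi^\rho\circ\iota\circ h$, and the class $[\iota_s^*\lambda]\in H^1(K;\bR)$ is constant;
\item for each integer $N$ there is a path $J^N_s\in\cJ(M)$ with $J_1^N=\psi^\rho_*J_0^N$ and $\hbar(\iota_s,J^N_s)\geq N$ for all $s$.
\end{enumerate}
\end{defin}

\begin{lem}
If an embedded Lagrangian $K$ is Hamiltonian isotopic to $\psi^\rho(K)$ for some $\rho\neq1$, then its inclusion is self-similar.
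\end{lem}
\begin{proof}
Applying $\psi^{1/\rho}$ to the isotopy if necessary, we may assume that $\rho>1$. Let $\varphi_s$ be a compactly supported Hamiltonian isotopy with $\varphi_1(K)=\psi^\rho(K)$. Then $\iota_s=\varphi_s\circ\iota$ satisfies the first condition.

The map $g=\varphi_1^{-1}\circ\psi^\rho$ preserves $K$ and $\cJ(M)$, and multiplies $\omega$ by $\rho$. Choose a path $J_s\in\cJ(M)$ with $J_1=g_*J_0$. By removal of singularities and Gromov compactness, there is an $\epsilon>0$ with $\hbar(\iota,J_s)\geq\epsilon$ for all $s$. The path $(\varphi_s)_*g^j_*J_s$ runs from $g^j_*J_0$ to $\psi^\rho_*g^j_*J_0$, and its value of $\hbar$ along $\iota_s$ is at least $\rho^j\epsilon$. It remains to take $j$ large.
\end{proof}

\section{The module defined by a non-exact Lagrangian}\label{sec:module}
In this section and the next, we fix a self-similar immersion $\iota$ which is not exact, together with the data of Definition \ref{def:selfsimilar}. We assume that the paths are constant near $s=0,1$, and extend them to $s\in\bR$.

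\subsection{Coefficients}
The periods of $\iota^*\lambda$ form a non-zero finitely generated subgroup $\Gamma\subset\bR$. Since $\iota^*\lambda$ is cohomologous to $\rho\,h^*\iota^*\lambda$, we have $\rho\Gamma=\Gamma$. Let $\Lambda$ be the Novikov field of series $\sum_{a\in\Gamma}c_aT^a$, with $c_a\in\bfk$, having finitely many terms below any given exponent. Write $v$ for its valuation. Choose a non-zero homomorphism $\eta\co\Gamma\to\bF_2$, and define an automorphism and a derivation of $\Lambda$, both $\bfk$-linear, by
\begin{equation}
\sigma(T^a)=T^{\rho a},\qquad D(T^a)=\eta(a)T^a.
\end{equation}

Our curve counts will depend on $N$, and will satisfy their relations only up to errors whose valuation grows with $N$. To remove these errors, fix a non-principal ultrafilter on the positive integers. Let $\bF$ be the ring of sequences $(x_N)$ in $\Lambda$ with $v(x_N)$ bounded below, modulo those for which $v(x_N)\to\infty$ along the ultrafilter. This is a field containing $\Lambda$: if $(x_N)$ is non-zero in $\bF$, then $v(x_N)$ is bounded above on a set in the ultrafilter, where we may invert term by term. Since $v(\sigma x)=\rho v(x)$ and $v(Dx)\geq v(x)$, both $\sigma$ and $D$ extend to $\bF$.

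\begin{lem}\label{lem:fixed}
If $x\in\bF$ is fixed by $\sigma$, then $Dx=0$.
\end{lem}
\begin{proof}
Write $x_N=c_N+y_N$, where $c_N\in\bfk$ and $y_N$ has no constant term. The valuation of $\sigma x_N-x_N$ is $\min(v(y_N),\rho v(y_N))$, so $v(y_N)\to\infty$ along the ultrafilter. Thus $x$ is represented by $(c_N)$, which $D$ annihilates.
\end{proof}

\subsection{The module structure}\label{sec:structure}
For each object $L$, choose a compactly supported time-dependent Hamiltonian $H_L$ whose time-$1$ chords from $\iota(K)$ to $L$ are non-degenerate. Let $Y_L$ be the finite dimensional $\bfk$-vector space spanned by the pairs $(q,x)$, where $q\in K$ and $x$ is such a chord starting at $\iota(q)$.

Fix a base point $o\in K$, and a path from $o$ to $q$ for each generator. These paths close up the map $\gamma$ of any solution to a loop in $K$. We write $\ell(u)\in\Gamma$ for the integral of $\iota^*\lambda$ over this loop, using the boundary orientation. It is invariant under deformation and additive under gluing.

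Our domains are strips $\bR\times[0,1]$, with $K$-boundary $\bR\times\{0\}$ and with $d\geq0$ punctures on $\bR\times\{1\}$. The end $s=-\infty$ is the output, and the other ends are inputs. For $d\geq1$, such strips up to translation form the moduli space of discs with $d+1$ inputs. \emph{Module data} for $(\iota,J)$ are families of convex data on these domains, with $G=0$ and $d\alpha=0$, subject to the following conditions:
\begin{enumerate}
\item Along the $K$-boundary, $\iota_\xi=\iota$ and $J_S=J$.
\item On the ends $s\to\pm\infty$, we have $\bfH=H_L\,dt$ and $c=1$, and $J_S$ is a fixed family $J_{L,t}$. For $d=0$, this datum is used on the whole strip.
\item At each of the $d$ punctures, the datum is a rescaling of $(H\,dt,I_t)$.
\item At the boundary of the moduli space, the data are consistent in the sense of \cite[\S4.1]{A}. On components meeting the $K$-boundary they agree with module data having fewer punctures, without rescaling. On the other components they are rescalings of the data defining $\mu^d$.
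\end{enumerate}
For any rescaling factors in (3), there is a closed form $\alpha$ with the required behaviour on the ends, because it is unconstrained along $K$. The space of choices on each domain is thus contractible. The factor at a puncture determines the rescaling of any tree of discs attached there, so module data exist by induction on $d$.

For each $N$, we choose generic module data for $(\iota,J_0^N)$. \emph{Here and below, the Hamiltonian terms and boundary conditions are chosen independently of $N$, apart from uniformly small perturbations used to achieve transversality.} By Lemma \ref{lem:energy}, solutions with given inputs then satisfy
\begin{equation}\label{eq:energy}
0\leq E(u)\leq\ell(u)+C
\end{equation}
for a constant $C$ which does not depend on $N$. For large $N$, those with $\ell(u)<N/2$ therefore have energy less than $N$. They lie in a compact set by Lemma \ref{lem:compact}. No half-plane can bubble off along the $K$-boundary, since $\hbar\geq N$, and exactness excludes all other bubbles. These moduli spaces are hence compact up to the usual breaking.

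Let $x_N\in\Lambda$ be the sum of $T^{\ell(u)}$ over the rigid solutions with given asymptotic conditions and with $\ell(u)<N/2$; we set $x_N=0$ for the finitely many $N$ that are too small. By \eqref{eq:energy}, the sequence $(x_N)$ defines an element of $\bF$, which we call the \emph{count} of these solutions. Relations obtained from $1$-dimensional moduli spaces hold in $\Lambda$ up to terms of valuation at least $N/2-C'$, with $C'$ independent of $N$. They therefore hold exactly in $\bF$. All counts below are understood in this way.

Assume that $\cB$ is finite. Set $Y=\bigoplus_{L\in\cB}Y_L$ and $A=\bigoplus_{L,L'\in\cB}CW^*(L,L')$, and let $TA=\bigoplus_{d\geq0}A^{\otimes d}$ be the bar coalgebra, with differential $\delta$. The space
\[ \cE=\Hom_{\bfk}\big(TA,\End(Y)\otimes\bF\big) \]
is an algebra with differential $\partial\phi=\phi\circ\delta$ and product
\[ (\phi\phi')(a_d,\dots,a_1)=\sum_{i=0}^d\phi(a_d,\dots,a_{i+1})\circ\phi'(a_i,\dots,a_1). \]
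Counting strips defines an element $m\in\cE$, which vanishes on words that are not composable. The boundaries of the $1$-dimensional moduli spaces give the $A_\infty$ module equation $\partial m+m^2=0$. We write
\[ \partial_m\phi=\partial\phi+m\phi+\phi m. \]
A closed morphism from $m'$ to $m$ is an element $f$ with $\partial f+mf+fm'=0$. It is a quasi-isomorphism if its value on the empty word is one. The maps $\sigma$ and $D$ act on $\cE$ through the coefficients, and commute with $\partial$.

\subsection{The action of the Liouville flow}\label{sec:flow}
A \emph{marked strip} is a strip with $d$ punctures in which the point $(0,0)$ is distinguished; equivalently, we do not divide by translation. We use data on marked strips of the same kind as above, which restrict to module data on the unmarked strips that break off.

\begin{proof}[Proof of Proposition \ref{prop:module} (1)]
Rescale the module data for $(\iota,J_0^N)$ by $\rho$, and reparametrise $K$ by $h$. The result satisfies conditions (1)--(4) for $(\iota_1,J_1^N)$, except that the datum in (2) has been rescaled. The essential point is that (3) and (4) are invariant under rescaling, so that the new data define a module over the \emph{same} $A_\infty$ category.

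Solutions correspond under $(u,\gamma)\mapsto(\psi^\rho\circ u,h^{-1}\circ\gamma)$. Use this map to identify generators and to transport the reference paths. Since $[\iota^*\lambda]=[\iota_1^*\lambda]=\rho\,h^*[\iota^*\lambda]$, it multiplies $\ell$ by $\rho$. The new module is therefore $\sigma(m)$.

Now choose data on marked strips with $\iota_\xi=\iota_s$ and $J_S=J_s^N$ at $\xi=(s,0)$, which agree with the original data at the output end and with the new data at $s=+\infty$. The estimate \eqref{eq:energy} holds because $[\iota_s^*\lambda]$ is constant, and there is no bubbling because $\hbar(\iota_s,J^N_s)\geq N$. Counting solutions gives a closed morphism $f$ from $\sigma(m)$ to $m$. Its value on the empty word is a continuation map. The reversed path defines a homotopy inverse to it, by the usual argument, which only involves pairs $(\iota_s,J_s^N)$ from the given path.
\end{proof}

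\subsection{The class of a point}\label{sec:point}
Choose data on marked strips with $\iota_\xi=\iota$ and $J_S=J^N_0$ along the $K$-boundary, which agree with the original module data at both ends. Let $\nu\co[0,1]\to K$ be a loop based at $o$ whose period $a_\nu$ satisfies $\eta(a_\nu)=1$. We take $o$ and $\nu$ generic, so that the constraints below are transverse for every $N$.

Define $e\in\cE$ by counting solutions with $\gamma(0)=o$. Define $e_\nu\in\cE$ by counting pairs $(u,\theta)$, with $\theta\in[0,1]$, such that $\gamma(0)=\nu(\theta)$. Such a pair determines a loop in $K$: follow the reference path of the output, then $\gamma|(-\infty,0]$, and return to $o$ along $\nu|[0,\theta]$. Let $\ell_-(u,\theta)\in\Gamma$ be its period. We define $e'_\nu$ by counting the same pairs with weight $\eta(\ell_-(u,\theta))\,T^{\ell(u)}$.

\begin{proof}[Proof of Proposition \ref{prop:module} (2)]
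Consider the $1$-dimensional moduli spaces of pairs $(u,\theta)$. Both $\ell$ and $\ell_-$ are locally constant on them. Their boundary points are of four kinds: a disc or strip breaks off at the punctures; a strip breaks off at $s=+\infty$; a strip breaks off at $s=-\infty$; or $\theta\in\{0,1\}$. With weight $T^\ell$, these contribute $\partial e_\nu$, $e_\nu m$, $me_\nu$ and $e+e=0$. Hence $\partial_me_\nu=0$.

With weight $\eta(\ell_-)T^\ell$, the first two kinds contribute $\partial e'_\nu$ and $e'_\nu m$. If a strip $u'$ breaks off at $s=-\infty$, the glued pair has $\ell_-=\ell(u')+\ell_-(u,\theta)$. The third kind thus contributes $Dm\cdot e_\nu+me'_\nu$. Finally, each solution counted by $e$ appears once with $\theta=0$ and once with $\theta=1$, and the two values of $\ell_-$ differ by $a_\nu$. The fourth kind therefore contributes $e$. The sum of all these terms vanishes.
\end{proof}

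\section{The Cardy relation}\label{sec:cardy}
\subsection{Traces}
For a generator $w=a_d\otimes\dots\otimes a_1$ of the cyclic bar complex, with distinguished letter $a_d$, and for $\phi\in\cE$, set
\begin{equation}\label{eq:trace}
\tau_w(\phi)=\sum_{\substack{i,j\geq0\\ i+j<d}}\tr\Big(m(a_i,\dots,a_1,a_d,\dots,a_{d-j})\circ\phi(a_{d-j-1},\dots,a_{i+1})\Big).
\end{equation}
Extend this linearly in $w$. The sum runs over all ways of cutting the cyclic word into strings $w'$ and $w''$, with $a_d$ lying in $w'$.

\begin{lem}\label{lem:trace}
If $b$ is the Hochschild differential, then $\tau_w(\partial_m\phi)=\tau_{bw}(\phi)$.
\end{lem}
\begin{proof}
By cyclicity of the trace, $\tau_w(m\phi+\phi m)$ is the sum over all cuts of $\tr(m^2(w')\phi(w''))$, which equals $\tr(m(\delta w')\phi(w''))$. The term $\tau_w(\partial\phi)$ is the sum of $\tr(m(w')\phi(\delta w''))$. Together, these list all ways of first applying a product to a string of the cyclic word, and then cutting the result.
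\end{proof}

\subsection{From the closed sector to a point of $K$}
Equip the half-cylinder $[0,\infty)\times S^1$ with the boundary condition $\iota$ and the Hamiltonian term $(H+F)\,dt$. Choose $J_S$ to equal $J_0^N$ on the boundary, and to agree away from the boundary with the family defining symplectic cohomology. We perturb this datum near the boundary to achieve transversality. Counting solutions with an orbit as input, and with $\gamma=o$ at a fixed boundary point, defines
\[ \ev\co SC^*(M)\to\bF. \]
The $1$-dimensional moduli spaces can only break along a Floer cylinder, so $\ev$ vanishes on coboundaries.

\begin{lem}\label{lem:unit}
The value of $\ev$ on the identity is $1$.
\end{lem}
\begin{proof}
The identity is represented by the count of planes with Hamiltonian term $\kappa(s)(H+F)\,dt$, where $\kappa$ decreases from $1$ on the negative end to $0$. Gluing these to half-cylinders gives convex data on a disc with one boundary marked point. They remain convex when $\bfH$ is multiplied by a constant in $[0,1]$, so we may deform them to the datum with $\bfH=0$ and $J_S=J_0^N$. The count of solutions through $o$ is unchanged by the deformation. At its end, $\ell(u)$ is the area of $u$, so all discs with $\ell(u)<N/2$ are constant. These are regular, and exactly one satisfies $\gamma=o$.
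\end{proof}

\subsection{Annuli}
We use the $d$-dimensional moduli space of annuli from \cite[\S C.4]{A}. One boundary circle carries $d$ inputs and is the $L$-boundary. The other is the $K$-boundary, and carries one point opposite to the last input. This point is an output in \cite{A}; we treat it as a marked point, at which we require $\gamma=o$. The compactified moduli space has three kinds of faces:
\begin{enumerate}
\item The modulus is infinite. The annulus splits at an interior node into a disc of the kind defining $\OC$ and a half-cylinder.
\item The modulus is zero. The annulus splits at two boundary nodes into a strip, which carries the last input, and a marked strip. These faces are indexed by the pairs $(i,j)$ of \eqref{eq:trace}.
\item A disc carrying some of the inputs breaks off.
\end{enumerate}

We choose convex data on annuli as follows. The domain of a curve counted by $\OC$ is identified in \cite[\S5.3]{A} with $(-\infty,1]\times S^1$, punctured along its boundary. Rescale its datum so that it equals $(H+F)\,dt$ on the cylindrical end. On the annulus $[-l,1]\times S^1$, for large $l$, use the restriction of this datum, modified near $s=-l$ as on the half-cylinder. Over a further bounded interval of smaller values of $l$, multiply the term involving $F$ by a function of $l$ which interpolates between $1$ and $0$. These data are convex. They are consistent along faces of the third kind, because the data defining $\OC$ are.

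On the rest of the moduli space we take $G=0$ and $d\alpha=0$. On faces of the second kind, we use the data defining $m$ and $e$. These can be glued at both nodes, since by condition (2) of Section \ref{sec:structure} they agree on the corresponding ends. On faces of the third kind, we use the data on annuli with fewer inputs, and a rescaling of the data defining the higher products. The space of choices is again contractible, so these prescriptions extend by induction on $d$. Throughout, $J_S=J_0^N$ along the $K$-boundary.

\begin{proof}[Proof of Proposition \ref{prop:cardy}]
Counting rigid annuli defines a linear map $\mathcal H$ from the cyclic bar complex to $\bF$. Consider the $1$-dimensional moduli spaces with inputs $w$. Faces of the first kind contribute $\ev(\OC(w))$. On those of the second kind, the output of each strip is the input of the other, and the reference paths cancel in $\ell$; they contribute $\tau_w(e)$. Faces of the third kind, together with the breaking of Floer strips at the inputs, contribute $\mathcal H(bw)$. We conclude that
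\[ \tau_w(e)+\ev(\OC(w))+\mathcal H(bw)=0. \]
Apply this to the cycle $z$, and use Lemma \ref{lem:unit}.
\end{proof}

\section{Degenerate Liouville manifolds}\label{sec:examples}
\subsection{Torus bundles}\label{sec:torus}
We recall the examples of Geiges and Mitsumatsu \cite{Ge,Mi}. Let $\Phi\in SL_2(\bZ)$ have eigenvalues $\rho^{\pm1}$ with $\rho>1$, and let it act on $\bT=\bR^2/\bZ^2$. Choose linear coordinates in which $\Phi(q_1,q_2)=(\rho q_1,q_2/\rho)$. The cotangent lift of $\Phi$ takes $(p_1,p_2)$ to $(p_1/\rho,\rho p_2)$, so it generates a free and proper action of $\bZ$ on
\[ \tilde P=\{p_2>0\}\subset T^*\bT. \]
The quotient $P$, with the form $p\,dq$, is the \emph{torus bundle manifold}. It is the completion of the domain $\{|p_1p_2|\leq1\}$, which is the product of an interval with the mapping torus $\bT_\Phi$.

The Lagrangian embedding $i\co\bT\to P$ given by $p=(0,1)$ lies in the skeleton, and satisfies
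\begin{equation}\label{eq:torus}
i^*\lambda=dq_2,\qquad\psi^{1/\rho}\circ i=i\circ\Phi,\qquad\pi_2(P,i(\bT))=0.
\end{equation}
It is thus self-similar and not exact. This property persists under products, finite quotients and embeddings:

\begin{prop}\label{prop:embedding}
Let $V$ be a Liouville domain whose completion is finitely covered, compatibly with Liouville forms, by $P\times\tilde X$. Assume that $\tilde X$ is a Liouville manifold, possibly a point, containing a closed connected exact Lagrangian $Q$. If $j\co V\to M$ is an exact symplectic embedding of codimension $0$, then $M$ contains a self-similar immersion which is not exact. In particular, $M$ is degenerate.
\end{prop}
\begin{proof}
Write $\psi_V$ for the Liouville flow of $V$ and $\pi$ for the covering map. Let $K=\bT\times Q$. For $s\in[1,\rho]$, which we use as the parameter of our path, set
\[ \kappa_s(q,y)=\pi(i(q),\psi^sy),\qquad j_s=\psi^s\circ j\circ\psi_V^{1/s},\qquad\iota_s=j_s\circ\kappa_s. \]
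After moving $Q$ towards the skeleton by the Liouville flow, we may assume that all $\kappa_s$ take values in the interior of $\psi_V^{1/2\rho}(V)$. Each $j_s$ is an exact symplectic embedding of $V$, so $[\iota_s^*\lambda]=[dq_2]\neq0$ for all $s$. By \eqref{eq:torus}, we have $\iota_\rho=\psi^\rho\circ\iota_1\circ h$ for $h=\Phi\times\mathrm{id}$.

Choose $J\in\cJ(M)$ so that $j^*J$ is of contact type on the collar $V\setminus\psi_V^{1/2\rho}(V)$, and set $J_s=\psi^s_*J$. Then $j_s^*J_s$ is of contact type near $\partial V$. We claim that $\hbar(\iota_s,J_s)=\infty$.

Let $u$ be a half-plane of finite area, as in the definition of $\hbar$. By the length-area inequality, there are semicircles with radii tending to infinity whose images have length tending to zero. Their endpoints lie on $\iota_s(K)$, so their images eventually lie in the interior of $j_s(V)$. Applying Lemma \ref{lem:compact} (2) to the half-discs that they bound, we see that $u$ takes values in $j_s(V)$. It therefore lifts to $P\times\tilde X$, with boundary on the embedded Lagrangian $i(\bT)\times\psi^sQ$. The lift extends to a disc by removal of singularities. This disc has zero area, by \eqref{eq:torus} and the exactness of $Q$, so $u$ is constant.

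The last assertion follows from Theorem \ref{thm:main}.
\end{proof}

\subsection{Removing the topological obstruction}\label{sec:topology}
Let $\zeta=e^{\pi\sqrt{-1}/3}$. The complement of a small round disc about the origin in $\bC/\bZ[\zeta]$ is invariant under multiplication by $\zeta$. It has an equivariant handle decomposition, with $0$-handles at the two points whose stabiliser has order $3$, and $1$-handles at the three points whose stabiliser has order $2$. It therefore has an invariant Weinstein structure. Let $\Sigma$ be the completion.

Choose a non-separating embedded circle $Q_\Sigma\subset\Sigma$. We may make it exact by flowing along a symplectic vector field with non-zero flux. Since the cocores span $H^1(\Sigma;\bF_2)$, one of them, say $\Pi_\Sigma$, meets $Q_\Sigma$ in an odd number of points. In the basis $x=1$, $y=\zeta$, the rotation acts on $H_1(\Sigma)$ by
\begin{equation}\label{eq:rotation}
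x\mapsto y,\qquad y\mapsto y-x.
\end{equation}
In particular, $\det(1-\zeta_*)=1$.

\begin{lem}\label{lem:six}
There is a simply connected Liouville domain of dimension $6$, with handles of index at most $3$, containing a domain $V$ as in Proposition \ref{prop:embedding}.
\end{lem}
\begin{proof}
Let $V$ have completion $(\tilde P\times\Sigma)/\bZ$, where the generator acts by $(\Phi,\zeta)$. This is covered by the product of $\Sigma$ with the torus bundle manifold of $\Phi^6$. It is homotopy equivalent to the mapping torus of $\Phi\times\zeta$ on $\bT\times\Sigma$. By the Wang sequence, $H^i(V;\bZ)=0$ for $i>4$, and $H^4(V;\bZ)$ is the cokernel of $1-(\Phi\times\zeta)^*$ on $H^2(\bT)\otimes H^1(\Sigma)$. This cokernel vanishes, because $\det\Phi=\det(1-\zeta_*)=1$.

The domain $V$ fibres over $\bT_\Phi$, with fibre the product of an interval and a punctured torus. Hence $\partial V$ is connected and $\pi_1(\partial V)\to\pi_1(V)$ is onto. Attach Weinstein $2$-handles along isotropic circles representing generators of $\pi_1(\partial V)$. The resulting domain and its boundary are simply connected, and its cohomology still vanishes above degree $3$. By Smale's theorem \cite{Sm}, a simply connected manifold of dimension at least $6$ with simply connected boundary has a handle decomposition with no more handles than its homology requires. Here, no handles of index greater than $3$ are needed.
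\end{proof}

In higher dimensions, we start from
\[ X_0=(\Sigma\times T^*S^1)/\bZ_6, \]
where the generator acts by $\zeta$ and by a sixth of a turn of the circle. This is the completion of the product of an interval with the mapping torus of $\zeta$, so it has handles of index at most $2$ and Euler characteristic $0$. Since the outer automorphism group of the free group on two generators is $GL_2(\bZ)$, Equation \eqref{eq:rotation} gives
\[ \pi_1(X_0)=\langle x,y,t\mid txt^{-1}=y,\ tyt^{-1}=x^{-1}y\rangle. \]
Killing $t$ kills this group. Attach a Weinstein $2$-handle along a Legendrian knot representing $t$, and complete. The result $X_1$ is simply connected, has Euler characteristic $1$, and has handles of index at most $2$. It is therefore contractible.

For $n\geq4$, let $V\subset U$ be Liouville domains with respective completions
\begin{equation}\label{eq:VU}
P\times X_0\times T^*(S^1)^{n-4}\qquad\text{and}\qquad P\times X_1\times T^*(S^1)^{n-4}.
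\end{equation}
The domain $V$ satisfies the hypothesis of Proposition \ref{prop:embedding}, with $\tilde X=\Sigma\times T^*(S^1)^{n-3}$ and $Q=Q_\Sigma\times(S^1)^{n-3}$. The tangent spaces to the cotangent fibres form a trivial Lagrangian subbundle of $TP$. Together with the contractibility of $X_1$, this gives a complex trivialisation of $TU$.

\begin{lem}\label{lem:ball}
One can attach a Weinstein cobordism to $U$ so that the union is diffeomorphic to a ball, and the trivialisation of $TU$ extends.
\end{lem}
\begin{proof}
Smoothly, $U$ is the product of the closed $(n-1)$-manifold $\bT_\Phi\times(S^1)^{n-4}$ with a compact contractible manifold of dimension $n+1\geq5$. The latter has handles of index at most $2$, so its boundary is simply connected, and hence a homotopy sphere. It follows that $(U,\partial U)$ is $(n-1)$-connected. This property is preserved by attaching handles of index at most $n$.

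For $i=1,\dots,n-1$ in turn, we kill $\pi_i$ by attaching handles of index $i+1$. Generators of $\pi_i$ are represented by disjoint embedded spheres in the boundary. Their normal bundles are stably trivial of rank $2n-1-i>i$, hence trivial. Since $\pi_iSO(2n-1-i)\to\pi_iSO(2n)$ is onto, the spheres can be framed so that the framing of the tangent bundle extends over the handles. Before the last step, the manifold is $(n-2)$-connected and has the homotopy type of an $(n-1)$-complex, so $\pi_{n-1}$ is free abelian. We kill a basis of it. The result is contractible with simply connected boundary, hence a ball by the $h$-cobordism theorem.

We have attached an almost complex cobordism with handles of index at most $n$, where $n>2$. By Eliashberg's existence theorem \cite[Theorem 13.1]{CE}, such a cobordism has a Weinstein structure which extends the given structure near its negative boundary, and which lies in the given almost complex homotopy class relative to that boundary.
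\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:weinstein}]
Take the domains of Lemmas \ref{lem:six} and \ref{lem:ball}. They are simply connected, so all their symplectic embeddings are exact. By Proposition \ref{prop:embedding}, any Liouville manifold of the same dimension which contains one of them is degenerate. A compact subset of a Weinstein manifold lies in a Weinstein subdomain, whose completion is non-degenerate by \cite[Theorem 1.4]{CDGG}.
\end{proof}

Homotopic Liouville domains have symplectomorphic completions \cite[Proposition 11.8]{CE}. None of these domains is therefore homotopic to a Weinstein domain.

\section{The failure of finite split-generation}\label{sec:generation}
\subsection{A sequence of Lagrangians}
We take $M$ to be $P$ if $n=2$, to be $P\times T^*S^1$ if $n=3$, and to be the completion of the ball of Lemma \ref{lem:ball} if $n\geq4$. In each case $M$ has a Liouville subdomain $V$ with completion $P\times X$, where $X$ has a finite cover $\tilde X$ containing a closed exact Lagrangian $Q$. The Liouville flow identifies $P\times X$ with an open subset of $M$.

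We also have a Lagrangian plane $\Pi\subset X$, invariant under the Liouville flow, with a lift $\tilde\Pi\subset\tilde X$ meeting $Q$ in an odd number of points. It is a point if $n=2$ and a cotangent fibre if $n=3$. If $n\geq4$, we let $\tilde\Pi$ be the product of $\Pi_\Sigma$ with a cotangent fibre; it embeds in $X$ because $\bZ_6$ acts freely on the circle. After a Hamiltonian perturbation, $Q$ is transverse to all lifts of $\Pi$.

The map $\Phi^p$ has $\rho^p+\rho^{-p}-2$ fixed points. For every large prime $p$, we may thus choose an orbit $O_p\subset\bT$ of $\Phi$ with $p$ elements. For $q\in O_p$, let $F_q=T_q^*\bT\cap\tilde P$. The union of these half-planes projects to a Lagrangian cylinder in $P$, one of those studied in \cite{CLMM}. Let $L_p$ be its product with $\Pi$. The form $\lambda$ vanishes on $L_p$.

For $n\geq4$, we must arrange that $L_p$ is properly embedded in $M$. This holds if the Legendrians at infinity miss the stable manifolds of the handles that we attached, first to $X_0$ and then to $U$. In both cases, these stable manifolds meet the contact boundary in isotropic submanifolds. Two isotropic submanifolds of a contact manifold are generically disjoint, so it suffices to perturb the gluing maps by generic contact isotopies.

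Each $L_p$ is diffeomorphic to $S^1\times\bR^{n-1}$, hence spin. Its Maslov class vanishes for our trivialisation, because the cylinder is tangent to the cotangent fibres.

\subsection{Difference modules}
A \emph{difference module} is a finite dimensional $\Lambda$-vector space with a bijective $\sigma$-semilinear map $\Theta$. These form an abelian category in which every object has finite length. The leading coefficient of the determinant of a matrix of $\Theta$ is independent of the basis, because $\sigma$ preserves leading coefficients. Replacing $\Theta$ by $\xi\Theta$, with $\xi\in\bfk^\times$, multiplies this invariant by $\xi$ raised to the dimension.

\begin{proof}[Proof of Theorem \ref{thm:degenerate}]
The manifold $M$ is degenerate by Proposition \ref{prop:embedding}. Let $\cB$ be a finite collection of Lagrangians, and let $\cW$ consist of $\cB$ and all the $L_p$.

Use the immersion of Proposition \ref{prop:embedding}, with $j$ the inclusion, so that $\iota_s=\kappa_s$. Since $\hbar=\infty$, no truncation is needed in Section \ref{sec:module}. The module $m$ and the quasi-isomorphism $f$ of Section \ref{sec:flow} are defined over $\Lambda$, on all of $\cW$. The module is cohomologically unital. Indeed, gluing the disc that defines the unit into a strip gives a convex datum, which is homotopic through convex data to the translation invariant one.

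The composition $\Theta=f\circ\sigma$ is a closed $\bfk$-linear endomorphism of this module. It is $\sigma$-semilinear and a quasi-isomorphism. Evaluating the module on twisted complexes and passing to cohomology, we obtain a cohomological functor $\mathsf H$ with values in difference modules. Consequently, if $\cB$ split-generates $L_p$, then every composition factor of $\mathsf H(L_p)$ occurs in
\[ \mathsf H(\cB)=\bigoplus_{L\in\cB}\mathsf H(L). \]

We now examine $\mathsf H(L_p)$. Take $H_{L_p}=0$. On strips without punctures and with boundary on $L_p$, choose almost complex structures of contact type on the collar of $V$, and Hamiltonian terms supported in its interior. By Lemma \ref{lem:compact} (2), the strips defining the differential and the continuation map lie in $V$. They lift to the covering space $\tilde P\times\tilde X$, with $K$-boundary on
\[ \{p=(0,1)\}\times\psi^sQ. \]
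The other boundary component of a lifted strip lies on a single component of the preimage of $L_p$. Thus, for each $q\in O_p$, the generators lying on $F_q\times\tilde\Pi$ span a direct summand of the Floer complex. Its dimension is the odd number $\#(Q\cap\tilde\Pi)$, so its cohomology $\mathsf H_q$ is non-zero.

The identification of generators in Section \ref{sec:flow} uses $h^{-1}=\Phi^{-1}\times\mathrm{id}$. It takes those on $F_q\times\tilde\Pi$ to those on $F_{\Phi^{-1}q}\times\tilde\Pi$. Since the continuation map preserves components, $\Theta$ maps $\mathsf H_q$ to $\mathsf H_{\Phi^{-1}q}$. Hence $\mathsf H'=\bigoplus_q\mathsf H_q$ is a non-zero difference submodule of $\mathsf H(L_p)$, with a $\bZ/p$-grading for which $\Theta$ has degree $1$. If $\xi^p=1$, multiplication by $\xi^i$ in degree $i$ is an isomorphism from $(\mathsf H',\Theta)$ to $(\mathsf H',\xi\Theta)$. The set of composition factors of $\mathsf H'$ is therefore invariant under multiplying $\Theta$ by $p$-th roots of unity.

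Suppose that $p$ is odd, that $p>\dim_\Lambda\mathsf H(\cB)$, and that $\cB$ split-generates $L_p$. A composition factor of $\mathsf H'$ then has dimension less than $p$, hence prime to $p$. Its $p$ twists are distinguished by the leading coefficients of their determinants, and they all occur in $\mathsf H(\cB)$. This contradicts $p>\dim_\Lambda\mathsf H(\cB)$.
\end{proof}

\begin{rem}
The argument for the failure of finite split-generation does not use Section \ref{sec:cardy}. Combined with \cite[Theorem 1.1]{A}, it gives a second proof that these manifolds are degenerate.
\end{rem}

\appendix
\section{Modules invariant under an automorphism of the scalars}\label{sec:algebra}
\begin{proof}[Proof of Lemma \ref{lem:algebra}]
Let $f$ be a quasi-isomorphism from $m'=\sigma(m)$ to $m$. We use a subscript $0$ for the value of an element of $\cE$ on the empty word. The complexes $(Y\otimes\bF,m'_0)$ and $(Y\otimes\bF,m_0)$ have the same dimension and isomorphic cohomology. There is thus an isomorphism of complexes inducing the same map on cohomology as $f_0$. Over a field, it is homotopic to $f_0$. Regard the homotopy as an element $\kappa\in\cE$ supported on the empty word, and replace $f$ by $f+\partial\kappa+m\kappa+\kappa m'$. Now $f_0$ is invertible, and hence so is $f$. This means that $m$ and $\sigma(m)$ lie in the same orbit of the action
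\begin{equation}\label{eq:gauge}
g*m=gmg^{-1}+(\partial g)g^{-1}
\end{equation}
of the group of units of $\cE$.

We next reduce to finite dimensions. Let $C_0\subset TA$ be spanned by the consecutive subwords, including the empty one, of the words on which $\tau_z$ evaluates its argument. Then $C=C_0+\delta C_0$ is a finite dimensional subcoalgebra which is closed under $\delta$. The trace $\tau_z$ factors through the quotient differential algebra
\[ \cE_C=\Hom_\bfk(C,\End(Y))\otimes\bF. \]
It vanishes on $\partial_m\cE_C$ by Lemma \ref{lem:trace}. It suffices to prove that $Dm=\partial_m\chi$ for some $\chi\in\cE_C$, for then $Dm\cdot\phi=\partial_m(\chi\phi)$.

Choose coordinates on $\cE_C$ defined over $\bfk$, and let $\mathcal G$ be its algebraic group of units. Let $\mathcal I$ be the ideal of polynomials over $\bF$ which vanish on $\mathcal G(\bF)*m$. This set is invariant under $\sigma$, so $\mathcal I$ is invariant under the action of $\sigma$ on coefficients. The polynomials in $\mathcal I$ of degree at most a given number have a unique basis in reduced echelon form, which $\sigma$ must fix. By Lemma \ref{lem:fixed}, $\mathcal I$ is therefore spanned by polynomials $R$ whose coefficients are annihilated by $D$. Applying $D$ to the equation $R(m)=0$, we obtain
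\[ dR_m(Dm)=0. \]
The group $\mathcal G$ is open in an affine space and $\bF$ is infinite, so $\mathcal G(\bF)$ is Zariski dense. Thus $\mathcal I$ generates the ideal of the orbit of $m$ over the algebraic closure of $\bF$. We have shown that $Dm$ is tangent to this orbit.

The orbit is a smooth locally closed subvariety. By \eqref{eq:gauge}, the stabiliser of $m$ consists of the units in $\ker\partial_m$, so the dimension of the orbit is the rank of $\partial_m$. The derivative of $g\mapsto g*m$ at the identity is $\partial_m$. The tangent space to the orbit is hence exactly the image of $\partial_m$, which completes the proof.
\end{proof}

\section{Compactness and energy estimates}\label{sec:energy}
Let $R_\bfH$ be the curvature of $\bfH$, which is the sum of $d_S\bfH$ and a Poisson bracket term. The energy of a solution satisfies the usual identity (see \cite[(8g)]{S})
\begin{equation}\label{eq:identity}
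E(u)=\frac12\int_S|du-X_\bfH|^2=\int_Sd(u^*\lambda-u^*\bfH)+\int_Su^*R_\bfH.
\end{equation}
For a convex datum, the bracket vanishes outside a compact subset of $M$, and there $R_\bfH=r^2d\alpha+d_S(G\beta)\leq0$.

The first lemma is the integrated maximum principle of Abouzaid and Seidel \cite[Lemma 7.2]{AS}, in the two forms that we need.

\begin{lem}\label{lem:compact}
\begin{enumerate}
\item The solutions for a compact family of convex data, with given asymptotic conditions, lie in a compact subset of $M$.
\item Let $V\subset M$ be an exactly embedded Liouville domain of codimension $0$, and let $\lambda'$ be a primitive of $\omega$ extending its Liouville form. Assume that $J_S$ is of contact type near $\partial V$, and that $\bfH$ is supported in the interior of $V$. Assume that the ends of $u$ lie in the interior of $V$, that each point of $\partial S$ is mapped either to the interior of $V$ or to a fixed Lagrangian on which $\lambda'$ vanishes, and that $u$ meets the interior of $V$. Then $u$ takes values in $V$.
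\end{enumerate}
\end{lem}
\begin{proof}
For (1), choose a level $r=R$ near which $G$ vanishes. We take it to enclose the immersions $\iota_\xi$, the asymptotic conditions, and the regions where \eqref{eq:convex} fails, where $J_S$ is not of contact type, or where the other boundary conditions are not conical. After a small change of $R$, both $u$ and its boundary values are transverse to this level. The surface $S'=u^{-1}\{r\geq R\}$ is compact and misses the $K$-boundary. Let $\partial'S'$ be its intersection with $u^{-1}\{r=R\}$.

On the rest of $\partial S'$, both $u^*\lambda$ and $u^*\bfH$ vanish. Along $\partial'S'$, we have $\bfH=R^2\alpha$ and $\lambda(X_\bfH)=2R^2\alpha$. Equation \eqref{eq:identity} gives
\[ E(u|S')\leq\int_{\partial'S'}\lambda(du-X_\bfH)+R^2\int_{\partial'S'}\alpha. \]
The last integral equals $\int_{S'}d\alpha\leq0$. On a positively oriented tangent vector $w$ to $\partial'S'$, the first integrand is $-d(r\circ u)(jw)$, where $j$ is the complex structure of $S$; this follows from \eqref{eq:floer} and the contact type condition. It is non-positive because $jw$ points into $S'$. Hence $du=X_\bfH$ on $S'$, so that $r\circ u$ is locally constant on $S'$ near $\partial'S'$. By transversality $\partial'S'$ is empty, and since $S$ is connected, so is $S'$.

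For (2), apply the same argument with $\lambda'$ in place of $\lambda$, with $\alpha=0$, and with a hypersurface parallel and close to $\partial V$.
\end{proof}

\begin{lem}\label{lem:energy}
For each family of data in Sections \ref{sec:module} and \ref{sec:cardy}, and each choice of inputs, there is a constant $C$ such that $E(u)\leq\ell(u)+C$ for all solutions. It does not depend on the almost complex structures.
\end{lem}
\begin{proof}
We bound the terms in \eqref{eq:identity}. The curvature vanishes on the ends, and is non-positive outside a compact subset of $M$ determined by $\bfH$. Its integral is therefore bounded above. By Stokes's theorem, the remaining term is the sum of the actions of the asymptotic conditions, which range over a finite set, and of $\int_{\partial S}(u^*\lambda-u^*\bfH)$.

The restriction of $\bfH$ to $\partial S$ vanishes on the ends. On the $L$-boundary it has compact support in $M$, and on the $K$-boundary it is evaluated on a compact set. Thus $\int_{\partial S}u^*\bfH$ is bounded.

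On the $L$-boundary, write $u(\xi)=\psi^{c(\xi)}y(\xi)$, and let $f_L$ be a primitive of $\lambda|L$, which is bounded. Then $u^*\lambda=c\,d(f_L\circ y)$, whose integral is bounded after integrating by parts. On the $K$-boundary, the constancy of $[\iota_s^*\lambda]$ implies that the map $(q,s)\mapsto\iota_s(q)$ pulls $\lambda$ back to $\iota^*\lambda+dg+g'\,ds$, with $g$ bounded and $g'$ compactly supported. The integral of $u^*\lambda$ there differs from $\ell(u)$ by a bounded amount.

The consistency of the data makes these bounds uniform over each compactified moduli space of domains, and none of them involves $J_S$.
\end{proof}

\end{document}
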